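\documentclass{article}

\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newcommand*{\vr}{\varrho}
\newcommand*{\la}{\lambda}
\newcommand*{\ve}{\varepsilon}
\newcommand*{\om}{\omega}
\newcommand*{\ga}{\gamma}
\newcommand*{\Zb}{\mathbb Z}
\newcommand*{\Rb}{\mathbb R}
\newcommand*{\Hc}{\mathcal H}
\newcommand*{\Sc}{\mathcal S}
\newcommand*{\Nc}{\mathcal N}
\newcommand*{\Ev}{\mathbf E}
\newcommand*{\Pv}{\mathbf P}
\newcommand*{\ind}{\mathbf 1}
\newcommand*{\wt}{\widetilde}
\newcommand*{\fl}[1]{\lfloor{#1}\rfloor}
\newcommand*{\ce}[1]{\lceil{#1}\rceil}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{ass}[tm]{Assumption}
\numberwithin{equation}{section}

\begin{document}
\title{Poisson domination and cube root fluctuations in deposition processes without product-form equilibria}
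\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study totally asymmetric attractive deposition processes with bounded occupation numbers and otherwise arbitrary nearest neighbor rates. Their stationary distributions are in general unknown. For all such rates we prove that the stationary current is dominated by a Poisson variable in the convex order. It follows that every density carries a stationary distribution whose density fluctuations are at most diffusive, with constants that do not depend on the rates. We then obtain KPZ bounds under a form of microscopic concavity, which we verify for an open set of rates. At almost every density the current across a characteristic fluctuates by at most $t^{1/3}$, and a second class particle by at most $t^{2/3}$. For i.i.d.\ initial occupations the order $t^{1/3}$ is exact wherever the flux has finite nonzero curvature.
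\end{abstract}

\noindent{\bf Keywords:} Attractive particle systems, current fluctuations, KPZ exponents, convex order, generalized exclusion, second class particle

\medskip
\noindent{\bf 2020 Mathematics Subject Classification:} 60K35, 82C22, 60E15

\section{Introduction}

In a one dimensional driven particle system with a single conserved quantity, the current across a characteristic of the hydrodynamic equation is predicted to fluctuate on the scale $t^{1/3}$ whenever the flux $\Hc$ is curved. The prediction does not mention the stationary distributions of the system, but most of what has been proved rests on knowing them. Earlier work can be sorted by how much is known about the model.

\medskip
\emph{Solvable models.} Exact formulas give the limit distributions for the totally and the partially asymmetric simple exclusion process \cite{joh,tw}, and even the joint space-time scaling limit \cite{ach}.

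\medskip
\emph{Product-form equilibria.} The coupling method of Cator and Groeneboom \cite{cg}, carried over to exclusion by Bal\'azs and Sepp\"al\"ainen \cite{bs}, gives the order of the fluctuations without such formulas. Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{bks} formulated it for a family of deposition processes under two hypotheses. One is an ordering of second class particles which they named microscopic concavity. The other is that the stationary distributions are product measures. The latter identifies the variance of the current with a moment of a second class particle, and is described in \cite{bks} as critical to the method. The results of \cite{qv} for finite range exclusion and of \cite{lns} for interacting diffusions also rely on product measures.

\medskip
\emph{Unknown equilibria.} The product measures of \cite{bks} come from algebraic identities among the rates, and these fail for generic rates as soon as a site can hold two particles. The hydrodynamic limit still holds \cite{sep,rez,bgrs}, but that theory leaves open even whether each density carries an extreme stationary distribution. In last passage percolation with general weights, a diffusive bound for the stationary increments has been singled out as the missing input for the exponent $1/3$; see \cite{ak,bash}. For recent progress on rotationally invariant first passage percolation see \cite{bss,ab}.

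\medskip
The present paper removes the product-measure hypothesis of \cite{bks} for totally asymmetric processes with bounded occupation numbers. There are three results.

(i) For \emph{all} attractive rates, the stationary current across an edge is dominated in the convex order by a Poisson variable with the same mean. For zero range processes the two are equal in distribution by Burke's theorem \cite{burke}. What survives of that theorem in general is an inequality, and it needs only monotonicity. It yields a stationary distribution at every density, with Gaussian concentration of the number of particles in an interval.

(ii) Under a form of microscopic concavity, the current across a characteristic has fluctuations of order at most $t^{1/3}$ at almost every density. This holds for stationary, i.i.d.\ and flat initial conditions. For i.i.d.\ initial conditions there is a matching lower bound whenever $\Hc''(\vr)<0$.

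(iii) Microscopic concavity holds under three explicit inequalities for the rates. The rates that satisfy them include a nonempty open set, so the $t^{1/3}$ bound survives every sufficiently small change of such rates. Apart from simple exclusion, none of them satisfies the algebraic conditions of \cite{bks}.

\medskip
Several things are not proved here. We do not treat brick removal, and we do not obtain the exponent $1/3$ without microscopic concavity. The lower bound is for i.i.d.\ initial occupations and not for the stationary process. The condition $\Hc''(\vr)<0$ is a hypothesis of that lower bound, since there is no formula for $\Hc$ from which to check it.

The proof of (i) inserts an infinitesimal amount of extra time into the dynamics and moves it to the remote past. It was suggested by the integration by parts of Gu and Quastel \cite{gq} for the KPZ equation, where a translation of the noise is traded for a contribution from the meeting of two polymers. The comparison of nearby densities in (ii) comes from \cite{cg,bs,bks}. The passage from diffusive increments to the exponent $1/3$ through disjoint tubes is a rigorous version of a known heuristic, one form of which is recorded in \cite{ak}. Our form of microscopic concavity resembles the approximate variational property of exclusion used in \cite{ach}. Its proof combines the geometric label bound of \cite{bks} with the exponential transformation of G\"artner \cite{gar}.

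Section \ref{sc:def} defines the processes and states the results. Section \ref{sc:stat} proves (i). The upper and lower bounds of (ii) are proved in Sections \ref{sc:ub} and \ref{sc:lb}. Section \ref{sc:conc} proves (iii) and bounds the second class particle. An appendix contains two elementary estimates.

\subsubsection*{Notation}
We write $\|\cdot\|_m$ for the $L^m$ norm and $a\wedge b$ for the pointwise minimum. Constants $C,c$ may change from line to line. They may depend on the rates, the density, the order of a moment and the constants in the assumptions, but never on time.

\section{Definitions and results}\label{sc:def}

\subsection{A family of deposition processes}

Fix an integer $K\ge1$ and let $I=\{0,\dots,K\}$. A \emph{profile} is a sequence $h=(h_i)_{i\in\Zb}$ of integer column heights whose occupation numbers $\om_i=h_{i-1}-h_i$ lie in $I$. Column $i$ grows by one brick at rate $p(\om_i,\om_{i+1})$. This moves a particle from site $i$ to site $i+1$, so $h_i(t)-h_i(0)$ is the current across the edge $(i,i+1)$. Throughout the paper the rates $p:I\times I\to[0,\infty)$ satisfy
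\begin{gather}
p(y,z)>0\quad\text{if and only if}\quad y\ge1\text{ and }z\le K-1,\label{eq:pos}\\
\partial_1p(y,z):=p(y+1,z)-p(y,z)\ge0,\quad \partial_2p(y,z):=p(y,z)-p(y,z+1)\ge0.\label{eq:mon}
\end{gather}
These are the totally asymmetric members of the family in \cite{bks} with finite single-site state space, except that we impose none of the conditions that produce product measures.

\subsection{Basic coupling}\label{sc:basic}

Let $\bar p=p(K,0)$ be the largest rate. Take a unit intensity Poisson process of points $(i,u,t)\in\Zb\times(0,\bar p)\times\Rb$, and at such a point let column $i$ grow if $u<p(\om_i,\om_{i+1})$. This is the usual graphical construction; see \cite{lig} for background. Processes driven by the same points are in \emph{basic coupling}. The construction commutes with adding an integer to all heights. By \eqref{eq:mon} it preserves the sitewise order of heights, and also the sitewise order of occupation numbers.

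The order of heights is preserved locally as well. Suppose two processes use the same points in the space-time region between two lattice paths. If one is below the other in this region at time zero, and on both paths at all times, then it stays below throughout the region.

\subsection{Stationary distributions and the hydrodynamic flux}

The first result uses nothing beyond \eqref{eq:pos} and \eqref{eq:mon}.

\begin{tm}\label{tm:stat}
There is a stochastically increasing family $\{\nu^\vr\}_{0<\vr<K}$ of translation invariant stationary distributions on $I^\Zb$, with $\Ev^\vr\om_0=\vr$, that has the following properties. Here $\Ev^\vr$ refers to the process started from $\nu^\vr$, and
\[
\Hc(\vr):=\Ev^\vr p(\om_0,\om_1).
\]

{\rm(a)} Let $t\ge0$ and let $\Pi$ be a Poisson variable with mean $\Hc(\vr)t$. For every convex function $\phi$ on $\Rb$,
\[
\Ev^\vr\phi\bigl(h_0(t)-h_0(0)\bigr)\le\Ev\,\phi(\Pi).
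\]

{\rm(b)} For all $\ell\ge1$ and $0\le\theta\le1/(2K)$,
\[
\Ev^\vr\exp\Bigl(\theta\Bigl|\sum_{i=1}^\ell\om_i-\vr\ell\Bigr|\Bigr)\le8\sqrt K\,\exp(4K^2\theta^2\ell).
\]
\end{tm}

It is shown in \cite{bgrs} that the extreme translation invariant stationary distributions are indexed by their densities, which form a closed subset of $[0,K]$. By (b) the empirical density is almost surely $\vr$ under $\nu^\vr$. Hence $\nu^\vr$ is the extreme distribution of density $\vr$, the closed set is all of $[0,K]$, and $\Hc$ is the hydrodynamic flux. This remark is not used below.

\subsection{Microscopic concavity}

Let $\Pv_a$ be the law of the process started from the profile $a$. Call a pair of profiles $(a,b)$ \emph{ordered} if the occupation numbers of $a$ are sitewise at most those of $b$. Then $a_i-b_i$ is nondecreasing in $i$, and $a\wedge b$ is a profile whose occupation numbers lie between those of $a$ and $b$. For a concave flux, the hydrodynamic solution started from a minimum is the minimum of the two solutions. We ask for this at the microscopic level, up to an error with an exponential tail.

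\begin{ass}\label{ass:mc}
There are constants $C_0,c_0>0$ such that for every ordered pair $(a,b)$ and all $i\in\Zb$, $y\in\Rb$ and $t,k\ge0$,
\begin{equation}
\Pv_{a\wedge b}\{h_i(t)\le y\}\le\Pv_a\{h_i(t)\le y+k\}+\Pv_b\{h_i(t)\le y+k\}+C_0e^{-c_0k}.\label{eq:mc}
\end{equation}
\end{ass}

This takes the place of the assumption of the same name in \cite{bks}. It involves only one-point marginals and does not refer to any stationary distribution. For random ordered pairs we apply it conditionally and integrate.

\begin{pr}\label{pr:conc}
Under Assumption \ref{ass:mc} the flux $\Hc$ is concave on $(0,K)$.
\end{pr}

A concave function has a second order Taylor expansion at almost every point, and we write $\Hc''(\vr)$ for its second derivative in this sense. Since $\Hc$ is bounded, for almost every $\vr$ there are $V=\Hc'(\vr)$ and $\kappa<\infty$ such that
\begin{equation}
|\Hc(\la)-\Hc(\vr)-V(\la-\vr)|\le\kappa(\la-\vr)^2\qquad\text{for all }0<\la<K.\label{eq:quad}
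\end{equation}
The number $V$ is the characteristic speed.

\subsection{Results}

An initial distribution is \emph{diffusive with density $\vr$} if $h_0(0)=0$ and, for every $m\ge1$, there is $C_m<\infty$ such that
\[
\Bigl\|\sum_{i=j+1}^{j+\ell}(\om_i(0)-\vr)\Bigr\|_m\le C_m\sqrt\ell\qquad\text{for all }j\in\Zb,\ \ell\ge1.
\]
Examples are i.i.d.\ occupation numbers with mean $\vr$, the flat profile $h_i=\fl{-\vr i}$, and by Theorem \ref{tm:stat} the stationary distribution $\nu^\vr$.

\begin{tm}\label{tm:main}
Let Assumption \ref{ass:mc} hold, and let $\vr$ satisfy \eqref{eq:quad}, as almost every density does.

{\rm(a)} For every diffusive initial distribution with density $\vr$ and every $m\ge1$ there is a constant $C$ such that
\[
\bigl\|h_{\fl{Vt}}(t)-(\Hc(\vr)-\vr V)t\bigr\|_m\le Ct^{1/3}\qquad\text{for all }t\ge1.
\]

{\rm(b)} Suppose also that $\Hc''(\vr)<0$, and that the initial occupation numbers are i.i.d.\ and nondegenerate with mean $\vr$. Then for every $m\ge1$,
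\[
0<\liminf_{t\to\infty}\frac{\Ev|h_{\fl{Vt}}(t)-\Ev h_{\fl{Vt}}(t)|^m}{t^{m/3}}\le\limsup_{t\to\infty}\frac{\Ev|h_{\fl{Vt}}(t)-\Ev h_{\fl{Vt}}(t)|^m}{t^{m/3}}<\infty.
\]
In particular the variance of the current across the characteristic has order $t^{2/3}$.
\end{tm}

The constants $C_m$ do not change when the initial profile is translated and recentered. So part (a) also describes the other directions.

\begin{cor}[Transport of initial fluctuations]
In the setting of Theorem \ref{tm:main}{\rm(a)}, for every $W\in\Rb$ and $t\ge1$,
\[
\bigl\|h_{\fl{Wt}}(t)-h_{\fl{Wt}-\fl{Vt}}(0)-(\Hc(\vr)-\vr V)t\bigr\|_m\le Ct^{1/3}.
\]
For i.i.d.\ initial occupation numbers with variance $s^2$, the variable $t^{-1/2}\bigl(h_{\fl{Wt}}(t)-(\Hc(\vr)-\vr W)t\bigr)$ therefore converges in distribution to a centered normal with variance $s^2|W-V|$.
\end{cor}

\subsection{Rates that satisfy microscopic concavity}

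\begin{ass}\label{ass:rates}
There is $0<\ga<1$ such that, whenever both sides are defined,
\begin{align}
\partial_1p(y+1,z)&\le\ga\,\partial_1p(y,z),\label{eq:c1}\\
\partial_2p(y,z)&\le\ga\,\partial_2p(y,z+1),\label{eq:c2}\\
\partial_1p(y,z+1)&\le\partial_1p(y,z).\label{eq:c3}
\end{align}
\end{ass}

\begin{tm}\label{tm:rates}
Assumption \ref{ass:rates} implies Assumption \ref{ass:mc}, and hence the conclusions of Theorem \ref{tm:main}.

Moreover, let $\vr$ satisfy \eqref{eq:quad}. Start from $\nu^\vr$ conditioned on $\om_0<K$, add a second class particle at the origin, and let $Q(t)$ be its position. Then $\|Q(t)-Vt\|_m\le Ct^{2/3}$ for every $m\ge1$ and all $t\ge1$.
\end{tm}

For example, let $p(y,z)=f(y)g(K-z)$ with $f,g$ strictly increasing, strictly concave and zero at $0$. For $\ga$ close to $1$, each inequality in \eqref{eq:mon} and \eqref{eq:c1}--\eqref{eq:c3} is then strict unless \eqref{eq:pos} forces both sides to vanish. So Assumption \ref{ass:rates} holds in a full neighborhood of $p$ in the $K^2$-dimensional space of rates.

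The product measures of \cite{bks} require
\[
p(x,y)+p(y,z)+p(z,x)=p(x,z)+p(z,y)+p(y,x).
\]
Taking $x=0$ and $y=K$ gives $\partial_2p(K,z)=\partial_1p(z,0)$. If $K\ge2$, then \eqref{eq:c1} and \eqref{eq:c2} would give $p(1,0)\le\ga^2p(1,0)$, which is false. Thus for $K\ge2$ every process covered by Theorem \ref{tm:rates} lies outside the family of \cite{bks}.

\section{Fluctuations of the stationary process}\label{sc:stat}

This section proves Theorem \ref{tm:stat}. Running the process a little longer has the same effect on a height as inserting a little extra time at any earlier moment. In a finite system, time inserted in the remote past either has no effect or lifts the whole profile by one, independently of recent events. This is how a Poisson process grows. We show that moving the insertion backward can only increase convex functions of the current. Applied to a column, this bounds the current. Applied to a tagged particle, it bounds the increments of the height in a second space-time direction. The two together control the spatial increments.

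\subsection{A Poisson bound for finite systems}

Let $\Lambda$ be a finite set. Let $\Sc\subset\Zb^\Lambda$ be invariant under adding the same integer to all coordinates, and suppose it consists of finitely many classes modulo this operation. Coordinate $x$ of a state $h$ increases by one at rate $c_x(h)\in[0,\bar p]$. This rate depends only on the class of $h$ and vanishes unless $h+e_x\in\Sc$, where $e_x$ is the unit vector at $x$. For a mark $z=(x,u)\in\Lambda\times(0,\bar p)$ put
\[
T_zh=h+e_x\ind\{u<c_x(h)\}.
\]
The process applies $T_z$ at the points $(z,t)$ of a Poisson process with intensity $dz\,dt$, where $dz$ is counting measure times Lebesgue measure. We make two assumptions.
\begin{itemize}
\item[(F1)] If $h\le h'$ and $h_x=h'_x$, then $c_x(h)\le c_x(h')$. Thus each $T_z$ preserves order.
\item[(F2)] There are $x_1,\dots,x_k\in\Lambda$ and $u_0>0$ such that $T_{(x_k,u_k)}\circ\dots\circ T_{(x_1,u_1)}$ maps all of $\Sc$ into one class whenever $u_1,\dots,u_k<u_0$.
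\end{itemize}
By (F2), the solutions started from all states merge modulo constants in finite time. So the process of classes has a unique stationary distribution $\pi$.

\begin{lm}\label{lm:poi}
Fix $x\in\Lambda$ and let $v=\pi(c_x)$. In the stationary process, $J_t=h_x(t)-h_x(0)$ is dominated in the convex order by a Poisson variable with mean $vt$.
\end{lm}

\begin{proof}
Every convex function is an increasing limit of Lipschitz convex functions, so let $\phi$ be convex and Lipschitz. Write $\nabla\phi(j)=\phi(j+1)-\phi(j)$. It suffices to prove
\begin{equation}
\frac d{dt}\Ev\phi(J_t)\le v\,\Ev\nabla\phi(J_t).\label{eq:diff}
\end{equation}
Indeed, let $\Pi_s$ be a rate $v$ Poisson process and $\phi_s(j)=\Ev\phi(j+\Pi_{t-s})$. These functions are convex and Lipschitz, and $\partial_s\phi_s=-v\nabla\phi_s$. So \eqref{eq:diff} makes $s\mapsto\Ev\phi_s(J_s)$ nonincreasing, and $\Ev\phi(J_t)\le\Ev\phi(\Pi_t)$.

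Fix $t$. For $s\ge0$ start two processes from $h$ and $h'$ at time $-s$, drive them by the same points, and put
\[
\Psi_s(h,h')=\Ev\,\phi\bigl(h'_x(t)-h_x(0)\bigr).
\]
Then $\partial_s\Psi_s=L_2\Psi_s$, where $L_2\Psi(h,h')=\int[\Psi(T_zh,T_zh')-\Psi(h,h')]\,dz$. Define
\[
\Gamma\Psi(h)=\int\bigl[\Psi(h,T_zh)-\Psi(h,h)\bigr]dz,\qquad R(s)=\pi(\Gamma\Psi_s).
\]
By the Markov property $\Ev\phi(J_{t+\eta})=\Ev\Psi_0(h(0),h(\eta))$. Hence $R(0)$ is the left side of \eqref{eq:diff}.

We claim that $R$ is nondecreasing. Let $L$ be the generator of a single process, and abbreviate $\Psi=\Psi_s$. Stationarity gives $\pi(L\Gamma\Psi)=0$, so $R'(s)=\pi(\Gamma L_2\Psi-L\Gamma\Psi)$. When both terms are expanded, everything cancels except
\[
(\Gamma L_2\Psi-L\Gamma\Psi)(h)=\iint\bigl[\Psi(T_{z'}h,T_{z'}T_zh)-\Psi(T_{z'}h,T_zT_{z'}h)\bigr]dz\,dz'.
\]
Symmetrizing in $z$ and $z'$, this is one half of the integral of
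\begin{equation}
\Psi(T_{z'}h,T_{z'}T_zh)-\Psi(T_{z'}h,T_zT_{z'}h)+\Psi(T_zh,T_zT_{z'}h)-\Psi(T_zh,T_{z'}T_zh).\label{eq:four}
\end{equation}
This vanishes if $T_zh=T_{z'}h$. It also vanishes if the two marks raise different coordinates of $h$, because then by (F1) each still acts after the other, and $T_zT_{z'}h=T_{z'}T_zh$.

In the remaining case exactly one of the marks, say $z$, acts on $h$. Put $h^0=h$, $h^1=T_zh$ and $h^2=T_{z'}T_zh$, so that $h^0\le h^1\le h^2$. Start coupled processes from these three states at time $-s$. Let $G_j$ and $F_j$ be the values of coordinate $x$ in the $j$th process at times $0$ and $t$. Then \eqref{eq:four} equals
\[
\Ev\bigl[\phi(F_2-G_0)-\phi(F_1-G_0)\bigr]-\Ev\bigl[\phi(F_2-G_1)-\phi(F_1-G_1)\bigr].
\]
This is nonnegative, since $F_2\ge F_1$, $G_1\ge G_0$ and $\phi$ is convex. The claim follows. For linear $\phi$ the same computation shows that $R$ is constant.

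It remains to let $s\to\infty$. As $h\le T_zh\le h+1$, an additional update at time $-s$ raises $h_x(t)$ by $0$ or $1$. Let $\Nc_s$ be the measure of the set of marks for which it raises $h_x(t)$. Then
\[
R(s)=\Ev\bigl[\Nc_s\,\nabla\phi(J_t)\bigr],
\]
and the choice $\phi(j)=j$ gives $\Ev\Nc_s=v$. With probability tending to one, all solutions merge modulo constants during $(-s,-s/2)$, and again during $(-s/2,0)$. On the first event $\Nc_s$ is determined by the history up to time $-s/2$. On the second, $J_t$ is determined by the points after time $-s/2$. Both $\Nc_s$ and $\nabla\phi$ are bounded, so $R(s)\to v\,\Ev\nabla\phi(J_t)$. This proves \eqref{eq:diff}.
\end{proof}

\subsection{Columns and particles on a ring}

Consider the deposition process on a ring of $N\ge2$ sites with $n$ particles, where $0<n<KN$, and in this subsection let $\vr=n/N$. We regard configurations as periodic configurations on $\Zb$. Lemma \ref{lm:poi} applies in two ways, both with $u_0=p(1,K-1)$. An update with a mark below $u_0$ performs its move whenever the move is possible.

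\medskip
\emph{Columns.} The coordinates are $h_1,\dots,h_N$, with $h_{i+N}=h_i-n$. Condition (F1) follows from \eqref{eq:mon}. For (F2), sweep sufficiently many times through the columns $1,\dots,N-1$. All particles end up packed against the right end of $\{1,\dots,N\}$, whatever the initial state. Thus there is a unique stationary distribution $\pi_{N,n}$, and it is translation invariant. Its flux $\Hc_N$ is positive because in every configuration some column can grow. The current $J_i(t)=h_i(t)-h_i(0)$ is dominated in the convex order by a Poisson variable with mean $\Hc_Nt$.

\medskip
\emph{Particles.} Label the particles so that their positions satisfy $X_k\le X_{k+1}$, $X_k<X_{k+K}$ and $X_{k+n}=X_k+N$. Let the highest label move when a particle leaves a site. The coordinates are now $X_1,\dots,X_n$. A particle $k$ at site $i$ with $X_{k+1}>i$ jumps at rate
\[
p\bigl(\#\{j\le k:X_j\ge i\},\ \#\{j>k:X_j\le i+1\}\bigr),
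\]
and otherwise it does not jump. If the other particles are moved to the right, the first count can only increase and the second can only decrease. This is (F1).

For (F2), sweep sufficiently many times through the particles $1,\dots,n-1$. In the final state each $k\notin n\Zb$ is blocked, either by $k+1$ with $X_{k+1}=X_k$, or by $k+K$ with $X_{k+K}=X_k+1$. Suppose $X$ and $X'$ are two such states with $X_0=X_0'$ and $\max_k(X'_k-X_k)>0$. A maximizer $k$ is not in $n\Zb$, and the particle that blocks it in $X$ is again a maximizer. Iterating gives labels $k_j\to\infty$ with $X_{k_j}-X_{k_0}\le(k_j-k_0)/K$. This contradicts $X_k/k\to N/n>1/K$. So the final state is unique up to translation.

The stationary distribution of this system is obtained from $\pi_{N,n}$ by giving label $0$ to a particle chosen uniformly from one period. Hence the displacement of a uniformly chosen particle in time $t$ is dominated in the convex order by a Poisson variable with mean $\Hc_Nt/\vr$.

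\begin{lm}\label{lm:ring}
The bound of Theorem \ref{tm:stat}{\rm(b)} holds under $\pi_{N,n}$.
\end{lm}

\begin{proof}
Let $S=h_0-h_\ell-\vr\ell=\sum_{i=1}^\ell\om_i-\vr\ell$. Choose $t=\vr\ell/\Hc_N$, and write $J_i=J_i(t)$ and $D_k=X_k(t)-X_k(0)-\ell$. A Poisson variable $\Pi$ with mean $\mu$ satisfies $\Ev e^{\alpha|\Pi-\mu|}\le2e^{\alpha^2\mu}$ for $0\le\alpha\le1$. The two dominations and translation invariance therefore give
\begin{equation}
\Ev e^{2\theta|J_i-\vr\ell|}\le2e^{4\theta^2\vr\ell},\qquad
\Ev\sum_{k:\,X_k(s)=i}e^{2K\theta|D_k|}\le2\vr\,e^{4K^2\theta^2\ell},\label{eq:two}
\end{equation}
for each site $i$ and for $s\in\{0,t\}$.

We may normalize the heights so that $h_i(s)=-\max\{k:X_k(s)\le i\}$. Neighboring heights differ by at most $K$. So if $X_k(0)=1$, or if $X_k(t)=\ell$, then
\[
|h_\ell(t)-h_0(0)|\le K(1+|D_k|).
\]
In the first case use $S(0)=h_0(0)-h_\ell(t)+J_\ell-\vr\ell$. In the second use $S(t)=h_0(0)-h_\ell(t)+J_0-\vr\ell$. By \eqref{eq:two}, the Cauchy--Schwarz inequality and stationarity, both
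\[
\Ev\bigl[e^{\theta|S|};\,\om_1\ge1\bigr]\qquad\text{and}\qquad\Ev\bigl[e^{\theta|S|};\,\om_\ell\ge1\bigr]
\]
are at most $4\sqrt K\exp(4K^2\theta^2\ell)$.

The reflected process of holes $K-\om_{\ell+1-i}$ belongs to our family, with rates $p(K-z,K-y)$. The first bound applied to it is the same bound for $\Ev[e^{\theta|S|};\,\om_\ell\le K-1]$. The events $\{\om_\ell\ge1\}$ and $\{\om_\ell\le K-1\}$ cover everything.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:stat}]
By basic coupling, $\pi_{N,n}$ is stochastically increasing in $n$. Choose a sequence $N\to\infty$ along which $\pi_{N,\fl{\vr N}}$ converges weakly for every rational $\vr\in(0,K)$. In an ordered coupling of the measures at densities $\vr_1<\vr_2$, a given site differs with probability at most $\vr_2-\vr_1+1/N$. So the convergence holds for every $\vr$. Call the limit $\nu^\vr$.

These limits are translation invariant, stochastically increasing, and have mean $\vr$. In a bounded space-time window, the dynamics on the ring and on the line agree with probability tending to one. Hence $\nu^\vr$ is stationary and the law of $J_0(t)$ converges. Also $\Hc_N\to\Hc(\vr)$, and $J_0(t)$ is at most the number of Poisson points in its column. So (a) passes to the limit for Lipschitz convex $\phi$, which suffices. Part (b) passes to the limit by Lemma \ref{lm:ring}.
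\end{proof}

\section{Upper bound of the main theorem}\label{sc:ub}

The idea is as follows. Suppose the stationary height along the characteristic fluctuates on a scale $\sigma$. Comparison with the densities $\vr\pm\ve$, together with Assumption \ref{ass:mc}, shows that this height is decided inside a space-time tube of width $\ell\approx\ve t+\sigma/\ve$. The heights at the ends of two adjacent disjoint tubes then behave like independent variables. By Theorem \ref{tm:stat} they differ by about $\sqrt\ell$. Thus $\sigma\lesssim\sqrt\ell$, and optimizing over $\ve$ gives $\sigma\lesssim t^{1/3}$.

Let $h^\la$ denote a stationary process of density $\la$ with $h^\la_0(0)=0$. Its mean and its centered version are
\[
\bar h^\la_i(s)=\Hc(\la)s-\la i,\qquad\wt h^\la=h^\la-\bar h^\la.
\]
Theorem \ref{tm:stat} gives, for every $m$ and uniformly in $\la$,
\begin{equation}
\|\wt h^\la_i(s)-\wt h^\la_j(s')\|_m\le C\bigl(1+|i-j|+|s-s'|\bigr)^{1/2}.\label{eq:inc}
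\end{equation}
In particular the estimates \eqref{eq:A1}--\eqref{eq:A3} of the appendix apply to $\wt h^\la(0)$. When several densities appear together we take their initial profiles to be ordered, which is possible because $\nu^\la$ is stochastically increasing.

\begin{proof}[Proof of Proposition \ref{pr:conc}]
Let $\la_1<\la<\la_2$ and $s=(\Hc(\la_2)-\Hc(\la_1))/(\la_2-\la_1)$. Let $g$ be the process started from $h^{\la_1}(0)\wedge h^{\la_2}(0)$. By \eqref{eq:A2} there is an almost surely finite integer $\Delta$ such that $h^\la(0)\ge g(0)-\Delta$, and basic coupling preserves this inequality. By \eqref{eq:inc}, both $h^{\la_1}_{\fl{st}}(t)/t$ and $h^{\la_2}_{\fl{st}}(t)/t$ converge in probability to $\Hc(\la_1)-\la_1s$. By \eqref{eq:mc} with $k=\sqrt t$, this number is an asymptotic lower bound for $g_{\fl{st}}(t)/t$. Hence $\Hc(\la)-\la s\ge\Hc(\la_1)-\la_1s$.
\end{proof}

\subsection{Choice of scales}\label{sc:scales}

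From now on $\vr$ satisfies \eqref{eq:quad}. Put
\[
\ve_1=\tfrac14\min(\vr,K-\vr),\qquad\mathcal I=[\vr-2\ve_1,\vr+2\ve_1],\qquad x_s=\fl{Vs},\qquad U^\la(s)=\wt h^\la_{x_s}(s).
\]
For $t\ge1$, $\la\in\mathcal I$ and a parameter $r\ge1$ define
\begin{equation}
\sigma=\sigma(t,\la)=\bigl(t^{2/3}+|\la-\vr|t\bigr)^{1/2},\qquad\ve=\frac{r\sigma^2}t,\qquad\ell=\ce{M\ve t},\qquad d=r\sigma,\label{eq:scales}
\end{equation}
where $M=20\kappa+25$. Then $|\la-\vr|\le\ve$, so $\la\pm\ve\in\mathcal I$ whenever $\ve\le\ve_1$. Since $\sigma^3\ge t$,
\begin{equation}
\ve\ell\ge25r^2\sigma,\qquad\ve\sqrt\ell\ge r^{3/2},\qquad\sqrt\ell\le C\sqrt r\,\sigma,\qquad\sigma(t,\la\pm\ve)\le\sqrt{2r}\,\sigma.\label{eq:rel}
\end{equation}
If $\ve\le\ve_1$, then \eqref{eq:quad} gives, for $0\le s\le t$ and $j\in\Zb$,
\begin{equation}
\bigl|\bar h^{\la\pm\ve}_{x_s+j}(s)-\bar h^\la_{x_s+j}(s)\pm\ve j\bigr|\le5\kappa\ve^2t+\ve\le\ve\ell/4.\label{eq:means}
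\end{equation}

\subsection{The stationary process}

\begin{pr}\label{pr:eq}
For every $m$ there is $C$ such that $\|U^\la(t)\|_m\le C\sigma(t,\la)$ for all $t\ge1$ and $\la\in\mathcal I$.
\end{pr}

Fix $m\ge4$ and $T\ge1$. Let $A\ge1$ be the smallest number such that
\[
\|U^\la(t)\|_m\le A\,\sigma(t,\la)\qquad\text{for all }1\le t\le T,\ \la\in\mathcal I.
\]
It is finite by \eqref{eq:inc}. We bound $A$ independently of $T$. No constant below depends on $T$ or $A$.

By stationarity, $\|U^\la(s)-U^\la(s')\|_m\le A\sigma(s-s',\la)+K$ for integers $0\le s'<s\le T$. Lemma \ref{lm:chain} then controls the maximum of $|U^\la|$ over integer times. The oscillation of $U^\la$ during a unit time interval is at most a constant plus the number of Poisson points in a bounded number of columns. The maximum of these oscillations up to time $t$ has $L^m$ norm at most $Ct^{1/m}$. Hence
\[
\Bigl\|\sup_{s\le t}|U^\la(s)|\Bigr\|_m\le CA\,\sigma(t,\la)\qquad(1\le t\le T,\ \la\in\mathcal I).
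\]

Now fix $t\le T$, $\la\in\mathcal I$ and $r\ge1$, and put $\delta=A^mr^{-3m/2}$. Suppose $\ve\le\ve_1$. The last display, translation invariance, \eqref{eq:inc} and \eqref{eq:rel} give
\begin{equation}
\Pv\Bigl\{\sup_{s\le t}|\wt h^{\la'}_{x_s+j}(s)|>\ve\ell/4\Bigr\}\le C\delta\qquad\text{for }\la'\in\{\la,\la\pm\ve\},\ |j|\le11\ell.\label{eq:line}
\end{equation}
By \eqref{eq:A1} and \eqref{eq:inc}, used with moments of order $3m$,
\begin{equation}
\Pv\Bigl\{\max_{|i|\le11\ell}|\wt h^\la_i(0)|>d\Bigr\}+\Pv\bigl\{|\wt h^\la_{x_t+7\ell}(t)-U^\la(t)|>d\bigr\}\le C\delta.\label{eq:flat}
\end{equation}

The next lemma says that, up to an error of size $d$, the variable $U^\la(t)$ dominates the maximum of two independent copies of itself.

\begin{lm}\label{lm:double}
Let $F$ be the distribution function of $U^\la(t)$. There is $C_1\ge1$ such that for all $r\ge1$ and $y\in\Rb$,
\[
F(y-7d)\le F(y)^2+C_1\delta.
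\]
\end{lm}

\begin{proof}
If $\ve>\ve_1$, then $t\le Cr\sigma^2$, and \eqref{eq:inc} gives $\Pv\{|U^\la(t)|>d\}\le C\delta$. The claim follows by considering $y\ge d$ and $y<d$ separately. So assume $\ve\le\ve_1$.

\emph{A lower barrier.} Let $k_0=\ce{\ve\ell}\le\frac54\ve\ell$, and let $g$ be the process started from
\[
\bigl(h^{\la-\ve}(0)+k_0\bigr)\wedge h^\la(0)\wedge\bigl(h^{\la+\ve}(0)+k_0\bigr).
\]
Put $Y=g_{x_t}(t)-\bar h^\la_{x_t}(t)$. We first show that
\begin{equation}
\Pv\{Y\le y\}\le F(y+2d)+C\delta\qquad\text{for all }y.\label{eq:Y}
\end{equation}
The first two profiles in the minimum form an ordered pair, and so do their minimum and the third. Apply \eqref{eq:mc} twice with $k=d$. This bounds the left side of \eqref{eq:Y} by
\[
F(y+2d)+\sum_\pm\Pv\bigl\{h^{\la\pm\ve}_{x_t}(t)+k_0-\bar h^\la_{x_t}(t)\le y+2d\bigr\}+2C_0e^{-c_0d}.
\]
The last term is at most $C\delta$ because $d\ge r$. If $y+2d<\ve\ell/2$, the sum is at most $C\delta$ by \eqref{eq:means} and \eqref{eq:line}. Otherwise $F(y+2d)\ge1-C\delta$ by \eqref{eq:line}. This proves \eqref{eq:Y}.

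In basic coupling $g$ stays below $h^\la$ and below $h^{\la\pm\ve}+k_0$. By \eqref{eq:means}--\eqref{eq:flat}, outside an event of probability $C\delta$,
\begin{equation}
\begin{aligned}
g_i(0)&\le\bar h^\la_i(0)+d&&\text{for }|i|\le3\ell,\\
g_i(s)&\le\bar h^\la_i(s)-\ve\ell&&\text{for }i=x_s\pm(3\ell+1),\ s\le t.
\end{aligned}\label{eq:good}
\end{equation}
For the second line use the density $\la+\ve$ on the right and $\la-\ve$ on the left.

\emph{Two tubes.} Let $g'$ and $g''$ be independent copies of $g$, with corresponding variables $Y'$ and $Y''$. Translate $g''$ and its Poisson points by $7\ell$ sites to the right, and lower it by $\ce{7\la\ell}$. The result satisfies the translate of \eqref{eq:good} outside an event of probability $C\delta$, and its height at $(x_t+7\ell,t)$ is at least $\bar h^\la_{x_t+7\ell}(t)+Y''-1$.

Build a stationary process $h^\la$ from an independent initial profile as follows. In the tube $\{(i,s):|i-x_s|\le3\ell\}$ use the Poisson points of $g'$. In the disjoint tube $\{(i,s):|i-x_s-7\ell|\le3\ell\}$ use those of the translated $g''$. Elsewhere use fresh points. Together these points form a Poisson process, so $h^\la$ has the correct law.

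Outside an event of probability $C\delta$, both barriers satisfy \eqref{eq:good}, and $h^\la$ avoids the events in \eqref{eq:flat} and the events in \eqref{eq:line} on the four lateral boundaries. Then each barrier is below $h^\la+\fl{2d}$ at time zero in its tube, and at all times on the boundary of its tube. By the local comparison of Section \ref{sc:basic}, the same holds throughout the tube. Thus
\[
U^\la(t)\ge Y'-2d,\qquad U^\la(t)\ge\wt h^\la_{x_t+7\ell}(t)-d\ge Y''-1-3d.
\]
Since $d\ge1$ and $Y',Y''$ are independent,
\[
F(y-5d)\le\Pv\{Y\le y\}^2+C\delta.
\]
Combine this with \eqref{eq:Y} and replace $y$ by $y-2d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:eq}]
Define $r_0\ge1$ by $C_1A^mr_0^{-3m/2}=1/8$, so that $r_0=CA^{2/3}$. For $r\ge r_0$ we have $C_1\delta\le1/8$ and $\log(1/(C_1\delta))\le Cr^{1/4}$. Let $\mu$ be the smallest median of $U^\la(t)$. Lemmas \ref{lm:double} and \ref{lm:max} give
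\[
\Pv\bigl\{|U^\la(t)-\mu|>Cr^{5/4}\sigma\bigr\}\le(r_0/r)^{3m/2}\qquad(r\ge r_0).
\]
In terms of $r^{5/4}$ this tail has exponent $6m/5>m$. Therefore $\|U^\la(t)-\mu\|_m\le Cr_0^{5/4}\sigma$. As $U^\la(t)$ has mean zero, $\|U^\la(t)\|_m\le CA^{5/6}\sigma$. This holds for all $t\le T$ and $\la\in\mathcal I$. Hence $A\le CA^{5/6}$, and $A$ is bounded independently of $T$.
\end{proof}

From here on \eqref{eq:line} and \eqref{eq:flat} hold for all $t\ge1$, with $C\delta$ replaced by $Cr^{-m}$ for any $m$.

\subsection{General initial distributions}

The height can be bounded from above using the initial profile in a window only.

\begin{lm}\label{lm:window}
Use the scales \eqref{eq:scales} and suppose $\ve\le\ve_1$. For every initial distribution and every $m$,
\[
\Pv\bigl\{h_{x_t}(t)>\bar h^\la_{x_t}(t)+5d\bigr\}\le\Pv\Bigl\{\max_{|i|\le\ell}\bigl(h_i(0)+\la i\bigr)>d\Bigr\}+Cr^{-m}.
\]
The constant does not depend on $t$, $\la$, $r$ or the initial distribution.
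\end{lm}

\begin{proof}
Let $f=h^\la(0)$. For an interval $B$ let $f^B$ be the profile that agrees with $f$ on $B$, has full sites to the left of $B$, and has empty sites to the right. Any profile that is below $f$ on $B$ is below $f^B$ everywhere. We have
\[
f=\bigl(f^{(-\infty,-\ell]}\wedge f^{[-\ell,\ell]}\bigr)\wedge f^{[\ell,\infty)},
\]
and both minima are taken over ordered pairs. Start processes from these three profiles, and let $Y^-$, $Y^0$, $Y^+$ be their heights at $(x_t,t)$ minus $\bar h^\la_{x_t}(t)$. Two applications of \eqref{eq:mc} give
\begin{equation}
\Pv\{U^\la(t)\le d\}\le\Pv\{Y^-\le3d\}+\Pv\{Y^0\le3d\}+\Pv\{Y^+\le3d\}+2C_0e^{-c_0d}.\label{eq:split}
\end{equation}
The left side is at least $1-Cr^{-m}$ by Proposition \ref{pr:eq}.

By \eqref{eq:A2} and \eqref{eq:rel}, outside an event of probability $Cr^{-m}$ we have $f_i\ge h^{\la+\ve}_i(0)+\frac34\ve\ell$ for all $i\ge\ell$. Then $f^{[\ell,\infty)}\ge h^{\la+\ve}(0)+\ce{\frac34\ve\ell}$ everywhere. By basic coupling, \eqref{eq:means} and \eqref{eq:line}, it follows that $Y^+\ge\ve\ell/4>3d$ outside an event of probability $Cr^{-m}$. The same holds for $Y^-$, using the density $\la-\ve$. So \eqref{eq:split} gives $\Pv\{Y^0>3d\}\le Cr^{-m}$.

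Finally, suppose $h_i(0)+\la i\le d$ and $f_i+\la i\ge-d$ for all $|i|\le\ell$. Then $h(0)\le f^{[-\ell,\ell]}+\fl{2d}$. Basic coupling and \eqref{eq:flat} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:main}{\rm(a)}]
Put $Z=h_{x_t}(t)-\bar h^\vr_{x_t}(t)$. This differs from the variable in the theorem by at most $K$. We have $\|Z\|_m\le Ct$ for every $m$, because the current is at most the number of Poisson points in its column. So we may assume that $t$ is large.

For the upper tail take $\la=\vr$, so that $\sigma=t^{1/3}$. Lemma \ref{lm:window} and \eqref{eq:A1} give, for every $m$,
\[
\Pv\{Z>5rt^{1/3}\}\le Cr^{-m}\qquad\text{for }1\le r\le\ve_1t^{1/3}.
\]
At the largest $r$ this probability is smaller than any power of $t$. By the Cauchy--Schwarz inequality and $\|Z\|_{2m}\le Ct$, larger values of $Z$ make a bounded contribution to the $m$th moment. Hence $\|Z^+\|_m\le Ct^{1/3}$.

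For the lower tail take $\la=\vr$ and $r=1$, so that $\ve=t^{-1/3}$. Let $g$ be started from $h^{\vr-\ve}(0)\wedge h^{\vr+\ve}(0)$. Since
\[
g_i(0)\le-\vr i-\ve|i|+|\wt h^{\vr-\ve}_i(0)|+|\wt h^{\vr+\ve}_i(0)|,
\]
estimate \eqref{eq:A3} shows that $\Delta=\sup_i(g_i(0)-h_i(0))$ satisfies $\|\Delta\|_m\le Ct^{1/3}$. In basic coupling $h(t)\ge g(t)-\Delta$. By \eqref{eq:mc} and \eqref{eq:means}, for all $k\ge0$,
\[
\Pv\{g_{x_t}(t)\le\bar h^\vr_{x_t}(t)-2k\}\le\sum_\pm\Pv\{U^{\vr\pm\ve}(t)\le Ct^{1/3}-k\}+C_0e^{-c_0k}.
\]
Proposition \ref{pr:eq} now gives $\|Z^-\|_m\le Ct^{1/3}$.
\end{proof}

\section{Lower bound of the main theorem}\label{sc:lb}

We raise the initial density by $Bt^{-1/3}$ on a window of length of order $t^{2/3}$. This changes probabilities by a bounded amount. The curvature of the flux then lowers the height by an amount of order $B^2t^{1/3}$, while Lemma \ref{lm:window} bounds the error by a multiple of $\sqrt B\,t^{1/3}$.

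\begin{proof}[Proof of Theorem \ref{tm:main}{\rm(b)}]
The upper bound follows from part (a). By Jensen's inequality it suffices to prove the lower bound for $m=1$. Let $Z$ be as in the previous proof, so that $|\Ev Z|\le C_2t^{1/3}$ for some $C_2$. Since $\Hc''(\vr)<0$, there is $\kappa'>0$ such that
\[
\Hc(\la)\le\Hc(\vr)+V(\la-\vr)-\kappa'(\la-\vr)^2\qquad\text{for $\la$ near }\vr.
\]

Fix $B\ge1$ and let $\la=\vr+Bt^{-1/3}$, so that $\sigma=\sqrt{B+1}\,t^{1/3}$. Let $\mu$ be the law of $\om_0(0)$. For large $t$, an exponential tilt of $\mu$ gives a law $\mu'$ with mean $\la$ and
\[
\sum_{y:\,\mu(y)>0}\mu'(y)^2/\mu(y)\le1+C(\la-\vr)^2.
\]
Use the scales \eqref{eq:scales}. Let $\Pv'$ be the law of the process when $\om_i(0)$ has law $\mu'$ for $-\ell<i\le\ell$ and law $\mu$ elsewhere.

Kolmogorov's maximal inequality gives
\[
\Pv'\Bigl\{\max_{|i|\le\ell}\bigl(h_i(0)+\la i\bigr)>d\Bigr\}\le C\ell/d^2\le C/r.
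\]
By Lemma \ref{lm:window} we can therefore fix $r$, independently of $B$, such that for large $t$, with $\Pv'$-probability at least $1/2$,
\[
Z\le\bar h^\la_{x_t}(t)-\bar h^\vr_{x_t}(t)+5d\le\bigl(-\kappa'B^2+5r\sqrt{B+1}\bigr)t^{1/3}+1.
\]
Now fix $B$ so large that the right side is at most $-(C_2+1)t^{1/3}$. Then the event $\mathcal E=\{Z\le\Ev Z-t^{1/3}\}$ has $\Pv'(\mathcal E)\ge1/2$.

The Cauchy--Schwarz inequality gives
\[
\tfrac14\le\Pv'(\mathcal E)^2\le\Pv(\mathcal E)\bigl(1+CB^2t^{-2/3}\bigr)^{2\ell}.
\]
The last factor is bounded in $t$ because $\ell\le Cr(B+1)t^{2/3}$. Hence $\Pv(\mathcal E)\ge c>0$, and $\Ev|Z-\Ev Z|\ge ct^{1/3}$ for large $t$.
\end{proof}

\section{Microscopic concavity for a class of concave rates}\label{sc:conc}

This section proves Theorem \ref{tm:rates}. Between two ordered processes we place an auxiliary profile $f$, for which $\ga^f$ evolves linearly in conditional expectation. Assumption \ref{ass:rates} makes $f$ grow no faster than the true process.

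\begin{lm}\label{lm:lin}
Let Assumption \ref{ass:rates} hold. Let $a(0),f(0),b(0)$ be profiles with occupation numbers $\eta\le\xi\le\om$. There is a joint process $(a,f,b)$ that preserves the order $\eta\le\xi\le\om$ and has the following properties.

{\rm(i)} Each of $a$ and $b$ is a copy of the deposition process.

{\rm(ii)} The profile $f(t)$ is stochastically below the deposition process started from $f(0)$.

{\rm(iii)} If $\alpha_1,\alpha_2\ge0$ and $\ga^{f_i(0)}\le\alpha_1\ga^{a_i(0)}+\alpha_2\ga^{b_i(0)}$ for all $i$, then for all $i$ and $t$,
\[
\Ev\bigl[\ga^{f_i(t)}\,\big|\,a(\cdot),b(\cdot)\bigr]\le\alpha_1\ga^{a_i(t)}+\alpha_2\ga^{b_i(t)}.
\]
\end{lm}

\begin{proof}
Write $j_i=\xi_i-\eta_i$ and $k_i=\om_i-\eta_i$, and let $P=p(\eta_i,\om_{i+1})$. Column $i$ makes three kinds of moves.
\begin{itemize}
\item At rate $P$ all three profiles grow.
\item At rate $p(\om_i,\om_{i+1})-P$ the profile $b$ grows and $a$ does not. The profile $f$ grows with probability
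\[
\alpha=\frac{1-\ga^{j_i}}{1-\ga^{k_i}}.
\]
\item At rate $p(\eta_i,\eta_{i+1})-P$ the profile $a$ grows and $b$ does not. The profile $f$ grows with probability $1-\beta$, where
\[
\beta=\frac{\ga^{-j_{i+1}}-1}{\ga^{-k_{i+1}}-1}.
\]
\end{itemize}
The rates are nonnegative by \eqref{eq:mon}. The second vanishes if $k_i=0$ and the third if $k_{i+1}=0$; in these cases set $\alpha=0$ or $\beta=0$. Otherwise $\alpha$ equals $0$ for $j_i=0$ and $1$ for $j_i=k_i$, and likewise for $\beta$. So the order $\eta\le\xi\le\om$ is preserved. The pair $(a,b)$ evolves autonomously and satisfies (i).

By \eqref{eq:c1}, the quantity $\ga^{-n}\partial_1p(\eta_i+n,\om_{i+1})$ is nonincreasing in $n$. So the first $j_i$ of the $k_i$ increments carry at least the fraction $\alpha$ of their sum:
\[
p(\xi_i,\om_{i+1})-P\ge\alpha\bigl(p(\om_i,\om_{i+1})-P\bigr).
\]
By \eqref{eq:c2}, the quantity $\ga^n\partial_2p(\eta_i,\eta_{i+1}+n)$ is nondecreasing in $n$. So the first $j_{i+1}$ of the $k_{i+1}$ decrements carry at most the fraction $\beta$ of their sum:
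\[
p(\eta_i,\xi_{i+1})-P\ge(1-\beta)\bigl(p(\eta_i,\eta_{i+1})-P\bigr).
\]
By \eqref{eq:c3},
\[
p(\xi_i,\xi_{i+1})\ge p(\xi_i,\om_{i+1})+p(\eta_i,\xi_{i+1})-P.
\]
These three inequalities show that $f_i$ grows at rate at most $p(\xi_i,\xi_{i+1})$. If a profile $g\ge f$ has $g_i=f_i$, its growth rate at $i$ is at least $p(\xi_i,\xi_{i+1})$, by \eqref{eq:mon}. So we can run a deposition process $g$ from $f(0)$ that grows whenever $f$ grows at a column where they agree, and makes up the rest of its rate with independent clocks. It stays above $f$, which proves (ii).

For (iii) let $Z_i=\ga^{f_i-a_i}$. Then $Z_{i-1}=\ga^{j_i}Z_i$ and $Z_{i+1}=\ga^{-j_{i+1}}Z_i$. The first move does not change $Z$. Averaged over the choice made by $f$, the second and third moves replace $Z_i$ by
\[
Z_i+\frac{1-\ga}{1-\ga^{k_i}}\,(Z_{i-1}-Z_i)\qquad\text{and}\qquad Z_i+\frac{\ga^{-1}-1}{\ga^{-k_{i+1}}-1}\,(Z_{i+1}-Z_i),
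\]
respectively. These are convex combinations whose coefficients depend only on $(a,b)$. Given the paths of $a$ and $b$, the variable $Z_i(t)$ almost surely depends on finitely many moves. Its conditional expectation is therefore a linear, order preserving function of $Z(0)$. The choices $f=a$ and $f=b$ show that this function maps $1$ to $1$ and $\ga^{b(0)-a(0)}$ to $\ga^{b_i(t)-a_i(t)}$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:rates}]
Take $f(0)=a(0)\wedge b(0)$ and $\alpha_1=\alpha_2=1$. Part (iii) and Markov's inequality give
\[
\Pv\{f_i(t)\le a_i(t)\wedge b_i(t)-k\}\le2\ga^k.
\]
With (i) and (ii) this is \eqref{eq:mc}, with $C_0=2$ and $c_0=\log(1/\ga)$.

We turn to the second class particle. Let $h(0)=h^\vr(0)$ and $h'_i(0)=h_i(0)+\ind\{i<0\}$, and condition on $\om_0(0)<K$. This event has probability at least $1-\vr/K$, so conditioning changes our probability bounds only by a constant factor. In basic coupling
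\[
h'_i(t)-h_i(t)=\ind\{i<Q(t)\}.
\]
Use the scales \eqref{eq:scales} with $\la=\vr$ and $\ve\le\ve_1$.

For the right tail apply Lemma \ref{lm:lin} with $a(0)=h^{\vr-\ve}(0)$, $f(0)=h(0)$ and $b(0)=h'(0)$. Initially $f_i=b_i$ for $i\ge0$ and $f_i\ge a_i$ for $i<0$, so $\ga^f\le\ga^a+\ga^b$. The profiles $f$ and $b$ differ by one particle at all times, and $b_i-f_i\in\{0,1\}$. By (iii), the conditional probability that $b_i(t)\ne f_i(t)$ is at most $\ga^{a_i(t)-b_i(t)}/(1-\ga)$. By (i) and (ii),
\[
\Pv\{Q(t)>i\}=\Ev\bigl(h'_i(t)-h_i(t)\bigr)\le\Ev\bigl(b_i(t)-f_i(t)\bigr)\le\Ev\min\Bigl(1,\frac{\ga^{a_i(t)-b_i(t)}}{1-\ga}\Bigr).
\]
Take $i=x_t+\ell$. Each of $a$ and $b$ is marginally within one unit of a conditioned stationary process. So \eqref{eq:means} and \eqref{eq:line} give $a_i(t)-b_i(t)\ge\ve\ell/4-1$ outside an event of probability $Cr^{-m}$. Hence $\Pv\{Q(t)>x_t+\ell\}\le Cr^{-m}$.

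For the left tail take $a(0)=h(0)$ and $f(0)=h'(0)$. Let $b(0)$ be $h^{\vr+\ve}(0)$, with a particle added at the origin if this is needed for the ordering, and with $b_0(0)=0$. Initially $f_i=a_i+1$ for $i<0$ and $f_i\ge b_i$ for $i\ge0$, so $\ga^f\le\ga\cdot\ga^a+\ga^b$. Now $f_i-a_i\in\{0,1\}$, and as before
\[
\Pv\{Q(t)\le i\}\le\Pv\{f_i(t)=a_i(t)\}\le\Ev\min\Bigl(1,\frac{\ga^{b_i(t)-a_i(t)}}{1-\ga}\Bigr).
\]
At $i=x_t-\ell$ this is at most $Cr^{-m}$, again by \eqref{eq:means} and \eqref{eq:line}.

We have shown that $\Pv\{|Q(t)-Vt|>Crt^{2/3}\}\le Cr^{-m}$ for every $m$ and $1\le r\le\ve_1t^{1/3}$. The particle jumps at rate at most $2\bar p$, so $\|Q(t)\|_m\le Ct$ for every $m$. The moment bound follows as in the proof of Theorem \ref{tm:main}(a).
\end{proof}

\appendix

\section{Two elementary estimates}

\begin{lm}\label{lm:chain}
Let $m\ge4$. Suppose $\|Y(j)-Y(j')\|_m\le\alpha|j-j'|^{1/3}+\beta|j-j'|^{1/2}$ for all integers $0\le j,j'\le\ell$. Then
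\[
\Bigl\|\max_{0\le j\le\ell}|Y(j)-Y(0)|\Bigr\|_m\le C\bigl(\alpha\ell^{1/3}+\beta\ell^{1/2}\bigr).
\]
\end{lm}

\begin{proof}
By the binary expansion of $j$, the difference $Y(j)-Y(0)$ is a sum of increments over dyadic intervals, at most one of each length $2^k\le\ell$. There are at most $\ell2^{-k}$ such intervals of length $2^k$. So the norm is at most
\[
\sum_{2^k\le\ell}(\ell2^{-k})^{1/m}\bigl(\alpha2^{k/3}+\beta2^{k/2}\bigr).
\]
The terms grow geometrically because $1/m<1/3$.
\end{proof}

Suppose $Y(0)=0$ and $\|Y(i)-Y(j)\|_m\le C_m|i-j|^{1/2}$ for all $i,j\in\Zb$ and all $m$. Then for every $m$, all $\ell\ge1$ and all $d,\ve>0$,
\begin{gather}
\Pv\Bigl\{\max_{|i|\le\ell}|Y(i)|>d\Bigr\}\le C(\sqrt\ell/d)^m,\label{eq:A1}\\
\Pv\bigl\{|Y(i)|>\ve|i|\text{ for some }|i|\ge\ell\bigr\}\le C(\ve\sqrt\ell)^{-m},\label{eq:A2}\\
\Bigl\|\sup_i\bigl(|Y(i)|-\ve|i|\bigr)\Bigr\|_m\le C/\ve\qquad(\ve\le1).\label{eq:A3}
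\end{gather}
The first is Lemma \ref{lm:chain} with Markov's inequality. The second follows by summing the first over the blocks $2^k\ell\le|i|<2^{k+1}\ell$. For the third, use the first two with $\ell=x/\ve^2$ and $d=x/\ve$. They show that for $x\ge1$ the supremum exceeds $x/\ve$ with probability at most $Cx^{-m}$, for every $m$.

\begin{lm}\label{lm:max}
Let $U$ have distribution function $F$ and smallest median $\mu$. Let $d>0$ and $0<\delta\le1/8$, and suppose $F(y-d)\le F(y)^2+\delta$ for all $y$. Then, with an absolute constant $C$,
\[
\Pv\{|U-\mu|>Cd\log(1/\delta)\}\le8\delta.
\]
\end{lm}

\begin{proof}
Let $y_-=\inf\{y:F(y)\ge4\delta\}$ and $y_+=\inf\{y:F(y)>1-4\delta\}$. Then $\mu\in[y_-,y_+]$ and $\Pv\{U\notin[y_-,y_+]\}\le8\delta$. For $y\in[y_-,y_+)$ we have $\delta\le\frac12F(y)(1-F(y))$. Hence $F(y-d)\le\frac12F(y)(1+F(y))$, and
\[
\frac{F(y-d)}{1-F(y-d)}\le\frac{1+F(y)}{2+F(y)}\cdot\frac{F(y)}{1-F(y)}\le\frac23\cdot\frac{F(y)}{1-F(y)}.
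\]
On $[y_-,y_+)$ the ratio $F/(1-F)$ lies between $4\delta$ and $1/(4\delta)$. So $y_+-y_-\le Cd\log(1/\delta)$.
\end{proof}

\end{document}
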